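\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xcolor,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\dfn}[1]{\textcolor{blue}{\emph{#1}}}
\newcommand{\Size}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{New Bounds on the Size of Sorting Networks with Reversal Faults}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1990, Assaf and Upfal raised the problem of sorting efficiently with comparators that return their outputs in the wrong order with a fixed small probability. Leighton, Ma, and Plaxton showed that $O(n(\log n)^{\log_2 3})$ comparators suffice, which left open whether the fault-free order $n\log n$ is attainable. We show that it is not: $\Omega(n(\log n)^{1.0004})$ comparators are necessary. We also lower the upper bound to $O(n(\log n)^{3/2})$, by building a reliable comparator from a corner growth process. The lower bound extends to Boolean circuits of fan-in two with short-circuit faults, where it improves a bound of Kleitman, Leighton, and Ma by a polynomial factor.
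\end{abstract}

\section{Introduction}\label{sIntro}

A \dfn{comparator}, or \dfn{gate}, $g$ reads two wires and produces two wires $g^-$ and $g^+$, which carry the smaller and the larger of the values read. A \dfn{network} consists of some input wires and a finite list of gates, each of which reads input wires or outputs of earlier gates. A wire may be read any number of times, so copying is free and reliable. The \dfn{size} of a network is its number of gates. A gate has a \dfn{reversal fault} if its two outputs are exchanged. For example, the three gates of $\min(\min(a,b),\min(a,b))$ return $\min(a,b)$ even when one of them is faulty.

Suppose that the gates are faulty independently with probability $\rho$. Let $\Size_\rho(n)$ be the least size of a network with $n$ inputs and $n$ designated output wires which, with probability at least $1-1/n$, sorts every input. Without faults the optimal size is $\Theta(n\log n)$, by the theorem of Ajtai, Koml\'os, and Szemer\'edi \cite{AKS}.

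Reversal faults are one of three classical fault types, and the other two are understood. A \emph{passive} fault, introduced by Yao and Yao \cite{YY}, skips the comparison. Ma \cite{Ma} showed that size $O(n\log n)$ then still suffices. A \emph{destructive} fault may also send one input to both outputs. Here the optimal size is $\Theta(n\log^2 n)$, by Assaf and Upfal \cite{AU} and Leighton and Ma \cite{LM}. Assaf and Upfal asked whether reversal faults admit smaller networks, and Leighton, Ma, and Plaxton proved the following.

\begin{theorem}[\cite{LMP}]\label{thmLMP}
For sufficiently small $\rho>0$, we have $\Size_\rho(n)=O(n(\log n)^{\log_2 3})$.
\end{theorem}

To our knowledge, neither the exponent $\log_2 3\approx1.585$ nor the trivial lower bound $\Omega(n\log n)$ has been improved since. In particular, it has remained open whether reversal faults can be tolerated at a constant factor in size. Our first main result lowers the exponent.

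\begin{theorem}\label{thmUpper}
For sufficiently small $\rho>0$, we have $\Size_\rho(n)=O(n(\log n)^{3/2})$.
\end{theorem}

Our second main result settles the constant-factor question in the negative.

\begin{theorem}\label{thmLower}
For every $\rho\in(0,1/2)$, we have $\Size_\rho(n)=\Omega_\rho(n(\log n)^{1.0004})$. The same bound holds if the network is only required to sort each fixed input with probability at least $1-1/n$.
\end{theorem}

Thus the overhead caused by reversal faults is $(\log n)^{\Theta(1)}$. We do not determine the exact exponent, and we have not optimized the constant $1.0004$.

Our upper bound has a parallel in Shen's analysis of random Ungar moves \cite{Shen}. Building on Ungar \cite{Ungar}, Shen projects a permutation to a binary string, reads the string as a Young diagram in a rectangle, and compares unreliable sorting with a process that removes corners of the diagram at random. We run a similar process inside a network. A working gate removes a corner and a faulty gate may add one. On $M$ wires, a step costs $M$ gates, whereas an error requires the faults to fill an area of order $M^2$. This gives the exponent $3/2$. The area barrier itself is familiar from the asymmetric exclusion process; see \cite{BBHM}.

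\subsection{Two Inputs and Short-Circuit Faults}

Both theorems reduce to the problem of comparing just two numbers. A close relative of that problem was studied by Kleitman, Leighton, and Ma \cite{KLM}. A gate of a Boolean circuit has a \dfn{short-circuit fault} if it outputs one of its inputs, chosen by an adversary. A circuit or network \dfn{tolerates $k$ faults} if it is correct on all inputs whenever at most $k$ gates are faulty.

\begin{theorem}[\cite{KLM}]
The least size of a circuit for the AND of two bits that tolerates $k$ short-circuit faults is $\Omega(k\log k/\log\log k)$ and $O(k^{\log_2 3})$.
\end{theorem}

They single out this gap as a central open question. Their lower bound also covers gates with many inputs. For gates with two inputs, we rule out size $k^{1+o(1)}$.

\begin{theorem}\label{thmTwo}
\begin{enumerate}[(a)]
\item The least size of a network for $\min(a,b)$ that tolerates $k$ reversal faults is $\Omega(k^{1.0005})$ and $O(k^{3/2})$.
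\item Let $f$ be a Boolean function that is neither a constant nor a variable. Every circuit for $f$ with arbitrary gates of fan-in at most two that tolerates $k$ short-circuit faults has size $\Omega(k^{1.0005})$.
\end{enumerate}
\end{theorem}

Section \ref{sPrelim} collects known tools, and Section \ref{sUpper} contains the upper bounds. Section \ref{sAttacks} develops a combinatorial description of harmful fault sets. Section \ref{sLower} uses it to obtain the lower bounds.

\section{Preliminaries}\label{sPrelim}

Logarithms have base $2$, and implied constants are absolute unless a subscript says otherwise. In this section and the next, $\rho$ is below a small absolute constant.

\subsection{Projections and Approximate Sorting}

A network with a fixed set of faults commutes with every nondecreasing map of the values. Hence its correctness may be checked on permutations, or on inputs from $\{0,1\}$. We use the following component of the construction behind Theorem \ref{thmLMP}.

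\begin{theorem}[\cite{LMP}]\label{thmApprox}
There is a network of size $O(n\log n(\log\log n)^2)$ which, with probability at least $1-1/n$, rearranges every input permutation so that each entry is within $O(\log n)$ places of its sorted position.
\end{theorem}

\subsection{Restoring a Bundle}

A bundle of $r$ wires \dfn{represents} $y$ if at most $r/4$ of them carry a value other than $y$. The next lemma is standard \cite{Pippenger,AU}.

\begin{lemma}\label{lemRestore}
There is a network with $r$ inputs, $r$ outputs, and size $O(r)$ that has the following property with probability at least $1-2^{-r}$: whenever its inputs represent $y$, at most $r/100$ of its outputs differ from $y$.
\end{lemma}
\begin{proof}
Let each output be the median of $\Delta$ independent uniformly chosen inputs, where $\Delta$ is a large odd constant. Fix a set of at most $r/4$ inputs. The probability that more than $r/200$ outputs draw a majority of their inputs from this set is at most $2^re^{-\Delta r/1600}<2^{-r}$. So we may fix a choice for which this happens for no such set. Each median takes at most $\Delta^2$ gates. The probability that more than $r/200$ medians contain a faulty gate is therefore at most $2^r(\Delta^2\rho)^{r/200}\le2^{-r}$.
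\end{proof}

\section{Proof of Theorem \ref{thmUpper}}\label{sUpper}

As in \cite{LMP}, we sort approximately, finish the job on bundles, and decode each bundle to one wire. The gain comes from the following lemma.

\begin{lemma}\label{lemColumn}
For every $\ell\ge1$, there is a network of size $O(\ell^{3/2})$ which, with probability at least $1-2^{-\ell}$, sorts every pair $(a,b)$.
\end{lemma}
\begin{proof}
By symmetry it suffices to compute the minimum. Let $M$ be even. Take registers $x_0,\dots,x_M$, and fill $x_0,\dots,x_{M-1}$ alternately with $a$ and $b$. Repeat the following step $4M^2$ times, and then output $x_0$.
\begin{enumerate}
\item Overwrite $x_M$ with a copy of $x_0$.
\item Compare $x_i$ with $x_{i+1}$ for all even $i<M$, and then for all odd $i<M$, placing the smaller value in $x_i$.
\end{enumerate}
This network has size $4M^3$. We may assume $\{a,b\}=\{0,1\}$. Put
\[
\Phi=\sum_{i=0}^{M}(M-i)x_i .
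\]
Up to a term depending only on the number of ones, $\Phi$ is the area of the Young diagram of the string $x_0\cdots x_M$. Overwriting $x_M$ does not change $\Phi$. Both $\Phi=0$ and $\Phi=\Phi_{\max}:=M(M+1)/2$ are absorbing, and the first gives the correct output. Initially $\Phi\le\Phi_{\max}-M^2/4$.

Consider a step before absorption. After the copy we have $x_M=x_0$, so the string has equally many descents $10$ and ascents $01$, say $D\ge1$ of each. Call a gate \dfn{active} if it reads unequal values. An active gate either sits on one of these $2D$ pairs or is adjacent to an active gate of the first layer. Hence at most $6D$ gates of the step are active. Let $f$ of them be faulty. Whether a gate is active is decided by earlier gates, so $f$ is stochastically dominated by a binomial variable with parameters $6D$ and $\rho$.

A working gate cannot disturb an adjacent descent. Thus each of the $D$ descents is swapped, lowering $\Phi$ by one, unless its own gate or an adjacent gate of the first layer is active and faulty. An active faulty gate spoils at most two descents and raises $\Phi$ by at most one. So the change in $\Phi$ satisfies
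\begin{equation}\label{eqDrift}
\Delta\Phi\le-D+3f .
\end{equation}
For $\rho\le1/200$, this gives $\mathbb{E}[2^{\Delta\Phi}]\le2^{-D}(1+7\rho)^{6D}\le3/4$, conditionally on the past. Hence $(4/3)^t2^{\Phi_t}$, stopped at absorption, is a supermartingale. It follows that $\Phi$ reaches $\Phi_{\max}$ with probability at most $2^{-M^2/4}$, and is never absorbed with probability at most $2^{M^2}(3/4)^{4M^2}\le2^{-M^2/4}$. Now take $M=O(\sqrt\ell)$ large enough, and sum over the two inputs and the two outputs.
\end{proof}

If there are at most $k$ faults in total and $M^2>12k$, then \eqref{eqDrift} forces absorption at $0$. This proves the upper bound in Theorem \ref{thmTwo}(a).

\begin{lemma}\label{lemDecode}
Let $r$ be a power of $256$. There is a network of size $O(r^{3/2})$ which, with probability at least $1-2^{-r/2}$, outputs $y$ whenever its $r$ inputs represent $y$.
\end{lemma}
\begin{proof}
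For $r\le256^2$, take a median using the comparators of Lemma \ref{lemColumn}. For larger $r$, apply Lemma \ref{lemRestore} and divide the outputs into $256$ equal bundles. At most $10$ of these fail to represent $y$. Attach $8$ recursively built decoders to each bundle. The probability that at least $768$ of the $2048$ decoders fail is at most $2^{2048}2^{-768r/512}\le2^{-r}$. Otherwise fewer than $848$ of their outputs differ from $y$, so the $1024$th smallest is $y$. By Lemma \ref{lemColumn}, we can select it with $O(r^{3/2})$ gates and failure probability $2^{-r}$.

The total failure probability is at most $3\cdot2^{-r}\le2^{-r/2}$. The size satisfies $T(r)\le2048\,T(r/256)+O(r^{3/2})$, and $2048<256^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmUpper}]
By Lemma \ref{lemColumn}, we may assume that $n$ is large. Duplicate each input. We will sort the resulting $2n$ values and keep every second output. First apply Theorem \ref{thmApprox}, which fails with probability at most $1/(2n)$. Afterwards, for some $w=O(\log n)$, every projection to $\{0,1\}$ is sorted outside an interval of $2w$ positions. Sort consecutive blocks of length $4w$, and then sort the blocks shifted by $2w$. No block sort enlarges the interval, and one of the blocks contains it. So the result is sorted.

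To sort a block, let $r$ be the least power of $256$ with $r\ge10\log n$, and copy each value into a bundle of $r$ wires. Follow Batcher's network \cite{Batcher}, replacing each comparator by $r$ parallel gates and restoring both output bundles with Lemma \ref{lemRestore}. Except with probability $2^r\rho^{r/5}\le2^{-r}$, at most $r/5$ of the parallel gates are faulty. Each output bundle then has at most $r/50+r/5<r/4$ wrong wires before it is restored. Finally, decode each bundle with Lemma \ref{lemDecode}.

These steps use $O(n(\log\log n)^2r+nr^{3/2})$ gates. They fail with probability $O(n^22^{-r/2})\le1/(2n)$.
\end{proof}

\section{Attacks on Networks}\label{sAttacks}

\subsection{Attacks and Balls}

\begin{definition}
An \dfn{attack} is a pair $(A,U)$ of disjoint sets of wires, where $A$ consists of gate outputs, such that every gate has at least as many of its two inputs in $A\cup U$ as it has outputs in $A$. The wires of $U$ are its \dfn{sources}, and it is an attack \dfn{on} every subset of $A\cup U$. It \dfn{uses} the gates with an output in $A$, and it lies \dfn{inside} any set containing these gates. A gate $g$ is \dfn{paid} if $g^-\in A$ and $g$ reads a wire outside $A\cup U$. The \dfn{cost} of the attack is the number of paid gates.
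\end{definition}

For a set $R$ of gates, let $d_R(x,y)$ be the least cost of an attack on $y$ inside $R$ whose only source is $x$, or $\infty$ if there is none. We write $d(x,y)$ when $R$ contains all gates. We also regard $R$ as a network, whose inputs are the wires that it reads but does not produce.

\begin{proposition}\label{propAttack}
\begin{enumerate}[(a)]
\item Suppose that the values are binary, the sources of $(A,U)$ carry $1$, and exactly the paid gates are faulty. Then every wire of $A$ carries $1$.
\item Every wire of $A$ is a descendant of a source. An attack on $y$ remains one, at no greater cost, when restricted to $y$ and its ancestors.
\item If the attacks $(A_i,U_i)$ use disjoint sets of gates, then $(\bigcup A_i,\bigcup U_i\setminus\bigcup A_i)$ is an attack whose cost is at most the sum of their costs.
\item We have $d_R(x,z)\le d_R(x,y)+d_R(y,z)$. If a path from $x$ to $y$ consists of $t$ gates of $R$, then $d_R(x,y)\le t$.
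\end{enumerate}
\end{proposition}
\begin{proof}
For (a), induct along the list of gates. If both inputs of a used gate lie in $A\cup U$, both outputs carry $1$. Otherwise exactly one input lies in $A\cup U$, exactly one output lies in $A$, and that output receives the larger value. Parts (b) and (c) are checked one gate at a time. For (d), by (b) we may take the attack from $x$ to use only gates up to the one producing $y$, while the attack from $y$ uses only later gates. Now apply (c). Lastly, the wires of a path form an attack.
\end{proof}

For an integer $s\ge1$, let $\varphi(s)$ be the least size of a network containing a wire $v$ with $d(x,v)\ge s$ for every input $x$. By part (d), $\varphi(s)\ge s$.

Call a set $R$ of gates \dfn{$s$-closed for $v$} if it contains every gate having an output $x$ with $d_R(x,v)<s$. The \dfn{ball} $B(v,s)$ is the smallest such set. It is obtained from the empty set by adding gates that violate this condition, one at a time. This description gives
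\begin{equation}\label{eqBall1}
d_{B(v,s)}(x,v)\le s\quad\text{for every wire $x$ read by a gate of }B(v,s).
\end{equation}
Regarding the ball as a network, we also get
\begin{equation}\label{eqBall2}
|B(v,s)|\ge\varphi(s)\quad\text{if every input $x$ has }d(x,v)\ge s.
\end{equation}

\subsection{Extending an Attack}

Given a set $U$ of wires and a number $S$, call a wire $x$ \dfn{near} if it is an input of the network and $d(x,u)<S$ for some $u\in U$. The next lemma lets us extend an attack without conflicts at the gates it already uses.

\begin{lemma}\label{lemExtend}
Let $(A,U)$ be an attack inside $B(v,a)$ with $v\in A$. Suppose that $d(x,v)\ge a+S$ for every input $x$. Then there is a network $H$, whose gates are the unused gates of $B(v,a+S)$, and a set $U^*$ of at most $|U|$ wires of $H$, with the following property.

Suppose $H$ has an attack on $U^*$ of cost $c$ in which all but $q$ sources are near (for $U^*$ and $S$). Then the original network has an attack $(A'',U'')$ inside $B(v,a+S)$ with $A\subset A''$ and $|U''|\le q$, whose cost exceeds that of $(A,U)$ by at most $c$.
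\end{lemma}
\begin{proof}
Discard the sources that no used gate reads. As long as some used gate has both inputs in $A\cup U$ and an output outside $A$, move that output into $A$. This costs nothing.

Now if $y\notin A$ is an output of a used gate, that gate has exactly one input $y'\notin A\cup U$. Define $y^*=(y')^*$ recursively in this case, and $y^*=y$ for all other wires. Form $H$ by letting the unused gates of $B(v,a+S)$ read $y^*$ in place of $y$. Put $U^*=\{u^*:u\in U\}$, where those members not produced in $H$ count as inputs of $H$.

We claim that every near input $x$ of $H$ lies in $A$. Take an attack in $H$ from $x$ on some $u^*$ of cost less than $S$. Let $y$ be its earliest wire that is read by a gate used by $(A,U)$; the wire $u^*$ is one such wire. Restrict the attack to $y$ and its ancestors. None of these ancestors has the form $z^*$ with $z\ne z^*$, so we obtain an attack in the original network. By \eqref{eqBall1}, it follows that $d_{B(v,a+S)}(x,v)<a+S$. Hence $x$ is produced by a gate of $B(v,a+S)$. This gate is used, since $x$ is an input of $H$. As $x=x^*$, we get $x\in A$.

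Given the attack $(A',U')$ in $H$, put
\[
A''=A\cup A'\cup\{y:y\ne y^*,\ y^*\in A'\cup U'\},\qquad U''=U'\setminus A.
\]
Then $A''\cup U''$ contains every $y$ with $y^*\in A'\cup U'$, and in particular it contains $U$. An old used gate that gains an output $y$ also gains the input $y'$. So $(A'',U'')$ is an attack, and each of its paid gates is paid in one of the two given attacks. By the claim, $|U''|\le q$.
\end{proof}

\subsection{Networks Without Copying}

If values are never copied, the number of faults needed for a given effect does not depend on the length of the network. The proof uses Lindstr\"om's correspondence between minors and disjoint paths \cite{Lindstrom}.

\begin{lemma}\label{lemNoCopy}
Consider a sequence of comparators acting in place on $L$ registers, each in either orientation. If some set of faults makes it transform $X\in\{0,1\}^L$ into $Y$, then some set of at most $L^2$ faults does so.
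\end{lemma}
\begin{proof}
Number the comparators $1,\dots,T$. Let $\mathcal F_t$ be the set of states after comparator $t$ from which suitable faults lead to $Y$. Let $G_t$ be the set of complex $L\times L$ matrices that agree with the identity outside the $2\times2$ block of comparator $t$. Let $V_t$ be the Zariski closure of $G_T\cdots G_{t+1}$. The varieties $V_T\subset\dots\subset V_0$ are irreducible and have dimension at most $L^2$. So at most $L^2$ of these inclusions are strict.

Identify states with subsets of the registers, and let $|Z|=|Y|$. By the Cauchy--Binet formula, the $(Y,Z)$ minor of a generic element of $G_T\cdots G_{t+1}$ is a sum over the possible sequences of states from $Z$ to $Y$. In each term, each block contributes $1$, one of its four entries, or its determinant. Distinct sequences give linearly independent terms. Hence $Z\in\mathcal F_t$ if and only if this minor does not vanish identically on $V_t$.

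It follows that $\mathcal F_{t-1}=\mathcal F_t$ for all but at most $L^2$ values of $t$. The set $\mathcal F_{t-1}$ is always invariant under exchanging the registers of comparator $t$. So when $\mathcal F_{t-1}=\mathcal F_t$, the working comparator maps $\mathcal F_{t-1}$ into $\mathcal F_t$. Starting from $X$, we need faults only at the remaining comparators.
\end{proof}

\section{Proof of Theorem \ref{thmLower}}\label{sLower}

Put $\eps=0.0005$. All our lower bounds follow from one statement about arbitrary networks.

\begin{theorem}\label{thmAttack}
We have $\varphi(k)=\Omega(k^{1+\eps})$. Equivalently, for every wire $v$ of a network with $N$ gates, some input $x$ satisfies $d(x,v)=O(N^{1/(1+\eps)})$.
\end{theorem}

\subsection{Proof Outline for Theorem \ref{thmAttack}}

Suppose the balls around $v$ grow almost linearly just beyond radius $r$. Then few wires enter $B(v,r)$, and if all of them carry $1$, the whole ball carries $1$ at no cost. We trace these sources backward. If two of them stayed apart for long, their separate balls would make the growth about twice as fast as assumed. So they should all merge into one source at a cost far below $r$. The ball around that source then adds too many gates to a ball around $v$ of radius barely above $r$.

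The obstacle is that two traces can reach the two different outputs of one gate. They cannot merge there, because a comparator conserves the number of ones. We show that at such a meeting a trace either passes through cheaply or gains an alternative route, and that enough alternative routes force a merge. The outcome is the following lemma.

\begin{lemma}\label{lemMain}
Let $S$ be a sufficiently large integer, let $M$ be an integer with $1000\le M\le S^{0.001}$, and let $\kappa\in(0,1]$ satisfy $\varphi(s)\ge\kappa s^{1+\eps}$ for all $s\le S$. Let $H$ be a network with at most $\Gamma\kappa S^{1+\eps}$ gates, where $\Gamma\le M$, and let $U$ be a set of at most $M$ wires. Then there is an attack on $U$ of cost at most $2M^2S$ in which all but at most $1.02\,\Gamma M^{7\eps}$ sources are near.
\end{lemma}

We first derive the theorems from this lemma, and prove it in Subsection \ref{ssMain}.

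\subsection{Proofs of Theorems \ref{thmAttack}, \ref{thmLower}, and \ref{thmTwo} Assuming Lemma \ref{lemMain}}

\begin{proof}[Proof of Theorem \ref{thmAttack}]
Fix a large integer $r_0$ and put $\kappa=r_0^{-\eps}$. We prove $\varphi(k)\ge0.99\kappa k^{1+\eps}$ by induction on $k$. For $k\le r_0$ this follows from $\varphi(k)\ge k$.

Let $k>r_0$, and suppose $d(x,v)\ge k$ for every input $x$. Write $V(r)=|B(v,r)|$. Let $r\le k$ be the largest integer with $V(r)\ge\kappa r^{1+\eps}$. By \eqref{eqBall2} we have $r\ge r_0$. If $r\ge0.999k$ we are done, so assume otherwise. The maximality of $r$ gives
\begin{equation}\label{eqGrowth}
V(r+s)-V(r)\le1.01\kappa r^\eps s\qquad(1\le s\le r/1000).
\end{equation}

Let $A$ consist of all outputs of the gates of $B(v,r)$, and let $U$ consist of the other wires they read. This is an attack of cost $0$. By \eqref{eqBall1}, every source is produced in $B(v,r+1)\setminus B(v,r)$, so $|U|\le3r^\eps$.

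Let $M$ descend through the powers of $10$, from the least one that is at least $\max(1000,3r^\eps)$ down to $1000$. For each $M$, put $S=\lfloor r/M^3\rfloor$, and let $D$ be the sum of the earlier values of $S$. For large $r_0$ we have $M\le S^{0.001}$, $D\le S/100$, and $D+S\le r/1000$. Suppose the current attack lies inside $B(v,r+D)$ and has at most $M$ sources. By \eqref{eqGrowth}, the network $H$ of Lemma \ref{lemExtend} has at most
\[
1.01\kappa r^\eps(D+S)\le1.05M^{3\eps}\cdot0.99\kappa S^{1+\eps}
\]
gates. Apply Lemma \ref{lemMain} with $0.99\kappa$ in place of $\kappa$, and then Lemma \ref{lemExtend}. We obtain a larger attack inside $B(v,r+D+S)$ with at most $1.1M^{10\eps}\le M/10$ sources. Its cost has grown by at most $2r/M$.

For $M=1000$ we have $1.1M^{10\eps}<2$. So the final attack has a single source $u$. It has cost at most $r/100$, and it lies inside $B(v,r+D')$ for some $D'\le r/1000$. Put $s=\lceil r/2\rceil$. By the triangle inequality, $B(v,r+D')$ is $s$-closed for $u$, and every input $x$ has $d(x,u)\ge s$. Thus $B(v,r+D')$ contains $B(u,s)$, which has at least $\varphi(s)\ge0.49\kappa r^{1+\eps}$ gates. All outputs of gates of $B(v,r)$ are proper descendants of $u$, so $B(u,s)$ is disjoint from $B(v,r)$. This contradicts \eqref{eqGrowth}.
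\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLower}]
Take a network of size $Z$ that sorts each fixed input with probability at least $1-1/n$. Run it with fault set $F$ on the input $x_i=\lceil i/2\rceil$. Let $E_j(F)$ be the set of gates that read two copies of $j$. Changing $F$ within $E_j(F)$ changes no value in this run, and so leaves $E_j(F)$ unchanged. The sets $E_j(F)$ are disjoint. Hence, with $N=\lceil2Z/\lfloor n/2\rfloor\rceil$, some $j\le n/2$ satisfies $\mathbb P(|E_j(F)|\le N)\ge1/2$.

Obtain $x'$ and $x''$ from $x$ by adding $1/2$ to $x_{2j-1}$ and to $x_{2j}$ respectively. On both inputs, output $2j-1$ should be $j$. Call $F$ \emph{bad} if this fails for one of them. The probability that $F$ is bad is at most $2/n$.

Suppose $F$ is not bad and $|E_j(F)|\le N$. Since the network commutes with rounding down, the wires carrying $j$ on input $x$ carry $j$ or $j+1/2$ on inputs $x'$ and $x''$. Gates outside $E_j(F)$ merely pass these values on. So these wires form a network with two inputs and gate set $E_j(F)$, where we rename the outputs of each gate according to its behavior under $F$. By Theorem \ref{thmAttack} and Proposition \ref{propAttack}(a), changing the status of at most $c=O(N^{1/(1+\eps)})$ gates of $E_j(F)$ makes $F$ bad.

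We have thus mapped every $F$ with $|E_j(F)|\le N$ to a bad set whose probability is at least $\rho^c$ times that of $F$. Each bad set has at most $(N+1)^c$ preimages. Therefore
\[
\frac2n\ge\frac12\Big(\frac{\rho}{N+1}\Big)^c.
\]
This gives $N^{1/(1+\eps)}\log(N+1)=\Omega_\rho(\log n)$, and so $N=\Omega_\rho((\log n)^{1.0004})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmTwo}]
The upper bound in (a) was proved in Section \ref{sUpper}. For the lower bound, apply Theorem \ref{thmAttack} to the output wire. Give the resulting input the value $1$ and the other input the value $0$, and use Proposition \ref{propAttack}(a).

For (b), view every gate as a function $g$ of two bits. Form a network from the gates with $g(0,0)=0$ and $g(1,1)=1$, taking the output of each to be $g^-$. Its inputs are the variables and the outputs of the other gates. Theorem \ref{thmAttack} gives an attack on the output from one input $x$, say of cost $c$. Short-circuit each paid gate to its input in the attack. The circuit then outputs the value of $x$.

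If $x$ is a variable, choose an assignment with $f\ne x$. Otherwise $x$ is produced by a gate with $g(b,b)=1-b$ for some bit $b$. On any assignment, at most one more fault makes this gate output $1-b$, and we choose an assignment with $f=b$. In both cases $c+1$ faults cause an error. Hence $c\ge k$.
\end{proof}

\subsection{Proof of Lemma \ref{lemMain}}\label{ssMain}

Put $P_i=M^{4i}$ and $\sigma_i=\lceil S/M^{7i}\rceil$, and let $I$ be least with $P_I\ge S^{0.05}$. Let $N$ be the size of $H$. Then
\[
P_I\le S^{0.054},\qquad\sigma_I\ge S^{0.9},\qquad N\le S^{1.002}.
\]
Call the first input of a gate $g$ the \dfn{parent} of $g^-$, and the second input the parent of $g^+$.

We scan the gates once, from last to first, while maintaining a collection of \dfn{lanes}. A lane has an \dfn{anchor} wire $c$, an integer \dfn{allowance} $s\ge1$, a \dfn{region} $R$ consisting of scanned gates, and a \dfn{stage} $i$. A wire $x$ is \dfn{open} for the lane if it is not produced by a scanned gate and $d_R(x,c)<s$. To \dfn{link to $x$} means to record a cheapest attack from $x$ on $c$ inside $R$, called a \dfn{link}, and then to make $x$ the anchor and empty the region. The life of a lane is divided into \dfn{stints}. At the start of a stint the region is empty and the allowance is $\sigma_i$.

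\begin{algorithm}\label{algStep}
Suppose that no wire is open for two lanes. The next gate $g$ is scanned as follows.
\begin{enumerate}
\item If no lane has an open output of $g$, do nothing.
\item If exactly one lane does, add $g$ to its region. If the lane now has no open wire, call its stint \dfn{exhausted}. In that case it links to an input of $g$, at cost at most $s$, and starts a new stint.
\item If two lanes do, call $g$ a \dfn{crossing}. Each of the two lanes has one open output $o$ of $g$, and acts as follows.
\begin{itemize}
\item If $o$ is its only open wire, it links to $o$ and subtracts the cost of the link from its allowance.
\item If it has another open wire $z$, it \dfn{splits}. A new copy of the lane links to $z$, the old lane links to $o$, and both start new stints.
\end{itemize}
The two lanes now anchored at $g^-$ and $g^+$ then move their anchors to the parents of these wires.
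\end{enumerate}
\end{algorithm}

Each gate enters at most one region, and a crossing enters none. The next algorithm controls the number of lanes.

\begin{algorithm}\label{algRound}
The scan is divided into \dfn{rounds}. The members of $U$ are called \dfn{owners}. Each owner $u$ has a current wire, initially $u$ itself. At the start of a round, every remaining owner receives one lane of stage $1$, anchored at its current wire. This lane founds a \dfn{family}. A lane created by a split joins the family of the lane it was copied from.

Let $e(u)$ be $\sigma_1$ times the number of exhausted stints of stage $1$ belonging to $u$, counted over all rounds. A round ends as soon as one of the following holds:
\begin{enumerate}[(i)]
\item some wire is open for two lanes;
\item some input of $H$ is open for a lane;
\item some remaining owner has $e(u)\ge0.99S$.
\end{enumerate}
Until then, apply Algorithm \ref{algStep} together with these rules.
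\begin{itemize}
\item Discard a family of stage $i\ge2$ once $\sigma_i$ times its number of exhausted stints reaches $S/M^i$.
\item When a family of stage $i$ has at least $P_i$ lanes, keep $P_i$ of them and discard all other lanes of the same owner. Each kept lane links to one of its open wires. If $i<I$, each starts a new stint and founds a family of stage $i+1$.
\item If instead $i=I$, follow parents for $\lfloor S^{0.96}\rfloor$ steps from each of the $P_I$ anchors. Since $P_I\lfloor S^{0.96}\rfloor>2N$, either one of these paths reaches an input or two of them share a wire. Keep only that lane or those two lanes, and call them \dfn{guided}. The only open wire of a guided lane is its anchor. In case 2 of Algorithm \ref{algStep}, it links at once to the parent of its anchor, at cost at most $1$.
\end{itemize}
\end{algorithm}

By construction, a guided lane passes at most $S^{0.96}$ gates before the round ends. We specify below how the current wires are updated between rounds.

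\begin{lemma}\label{lemStints}
\begin{enumerate}[(a)]
\item The regions of an exhausted stint of stage $i$ contain at least $\varphi(\sigma_i)$ gates in total.
\item A stint records at most $\sqrt{2N}+2$ links of positive cost.
\item Every remaining owner always has a lane.
\end{enumerate}
\end{lemma}
\begin{proof}
First, every input $x$ of a region $R$ that is not open satisfies $d_R(x,c)\ge s$. This is the definition if $x$ is not produced by a scanned gate. Otherwise $x$ was not open when its gate was scanned, since that gate neither joined the region nor ended it. Gates scanned afterwards cannot be used by an attack from $x$.

For (a), let the stint have regions $R_1,\dots,R_p$, with anchors $c_j$ and allowances $s_j$. For $j<p$, the region $R_j$ ended with a single open wire $o_j$, and $d_{R_j}(o_j,c_j)=s_j-s_{j+1}$. Form a network from disjoint copies of these regions by identifying $o_j$ with $c_{j+1}$. Consider an attack on $c_1$ from an input of this network, belonging to $R_j$ say. It costs at least $s_j$ in $R_j$, and at least $s_h-s_{h+1}$ in each $R_h$ with $h<j$. So it costs at least $s_1=\sigma_i$, which proves (a).

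For (b), all links but the last two at most are links to a unique open wire $o$. If such a link has positive cost, its region has an input $x\ne o$, since otherwise all outputs of the region would form an attack from $o$ of cost $0$. The region contains a path from $x$ to the anchor, so $|R|\ge d_R(x,c)\ge s$. These links occur at distinct allowances. If there are $p$ of them, then $1+\dots+p\le N$.

For (c), families of stage $1$ are discarded only when their owner advances. Suppose that all $P_{i-1}$ families of stage $i\ge2$ of some owner are discarded by the first rule. By (a), their regions contain at least
\[
P_{i-1}\cdot\frac{S}{M^i}\cdot\kappa\sigma_i^\eps\ge M^{3i-4-7i\eps}\kappa S^{1+\eps}>M\kappa S^{1+\eps}\ge N
\]
gates, which is impossible.
\end{proof}

In particular every round ends, since (ii) holds once all gates are scanned.

A \dfn{plan} for a set of owners in a given round places a token on the initial lane of each of them and follows the scan. A token stays on its lane, with two exceptions: at a split it may move to the new copy, and at a crossing the contents of the two lanes may be exchanged. No token may be on a lane when it is discarded. At the end of the round, each occupied lane links to one of its open wires, called the \dfn{destination} of its token. The \dfn{price} of the plan is the total cost of the links taken by tokens on lanes that are not guided.

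\begin{lemma}\label{lemPlan}
For every plan there is an attack on the current wires of its owners, inside the gates scanned during the round, whose sources are among the destinations. Its cost is at most the price plus $S^{0.97}$.
\end{lemma}
\begin{proof}
Join the links taken by the tokens and the crossing outputs they visit. By Proposition \ref{propAttack}(c), this is an attack. Beyond the price, it pays at most $2MS^{0.96}$ for guided links, and at most $1$ for each crossing $g$ at which only the lane at $g^-$ is occupied. We reroute the tokens so that there are few such crossings.

A round involves at most $MP_I^2\le S^{0.11}$ lanes. It has at most $N/\sigma_I$ exhausted stints and $O(S^{0.11})$ other stints, so it has at most $S^{0.12}$ stints in all. Mark each moment at which a lane is created or discarded, or at which a lane that is not guided records a link of positive cost. By Lemma \ref{lemStints}(b), the marks cut the round into at most $S^{0.64}$ intervals.

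Within an interval, regard the lanes as registers and the crossings, in their original order, as comparators. By Lemma \ref{lemNoCopy}, we can choose the exchanges so that the same lanes as before are occupied at both ends of the interval, and at most $S^{0.22}$ crossings are paid. The price is unchanged. The additional cost is at most $S^{0.64}S^{0.22}+2MS^{0.96}\le S^{0.97}$.
\end{proof}

We next estimate prices. The links that a plan takes from one stint of stage $i$ cost at most $\sigma_i$ in total. A family of stage $i$ has at most $3P_i$ stints that are not exhausted, and $3P_i\sigma_i\le6S/M^{3i}$. Let $\Delta e(u)$ be the increase of $e(u)$ during the round. Then one family of $u$ contributes to the price at most
\begin{equation}\label{eqFamily}
\Delta e(u)+6S/M^3\quad\text{in stage }1,\qquad\text{and}\qquad2S/M^i\quad\text{in stage }i\ge2.
\end{equation}
The token of $u$ can reach any lane of $u$ by a \dfn{direct route}, which makes no exchanges and visits one family in each stage. By \eqref{eqFamily}, a direct route has price at most $\Delta e(u)+3S/M^2\le S$. Direct routes of different owners never share a lane.

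\begin{lemma}\label{lemPair}
For any two distinct lanes of an owner $u$, there are another owner $u'$ and a plan for $\{u,u'\}$ that ends on these two lanes. The plan uses only lanes of $u$ and $u'$, and has price at most $3S$.
\end{lemma}
\begin{proof}
Put tokens on the two lanes and rewind the round, moving each along its direct route. They could collide only at a split, made at some crossing $g$, with one token on the new copy and the other on the old lane passing through $g$. In that case use the exchange at $g$ to move the latter token to the other lane of the crossing, and continue. The tokens thus stay on distinct lanes. Since $u$ began the round with one lane, one token eventually moves to a lane of another owner $u'$. From then on both follow direct routes.

Once the tokens are in different families of one stage, they stay in those families back to the start of the stage. So they visit at most two families of $u$ in each stage. By \eqref{eqFamily}, these contribute at most $2S$ to the price. The lanes of $u'$ contribute at most $S$.
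\end{proof}

\begin{proof}[Proof of Lemma \ref{lemMain}]
At the end of each round, we choose a plan for all remaining owners and remove one owner.
\begin{itemize}
\item In case (i), send two tokens to the common open wire. If the two lanes have different owners, use direct routes and remove either owner. If both belong to $u$, use Lemma \ref{lemPair} and remove $u'$.
\item In case (ii), send the owner of the lane directly to the open input, and remove it.
\item In case (iii), send $u$ directly to an open wire of one of its lanes, and remove it.
\end{itemize}
Every other owner goes directly to an open wire of one of its own lanes. The destinations become the new current wires. There are at most $M$ rounds, and they use disjoint sets of gates. By Lemma \ref{lemPlan}, they combine into an attack on $U$ of cost at most $M((M+1)S+S^{0.97})\le2M^2S$. Its sources are among the destinations of the owners removed in cases (ii) and (iii).

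Consider an owner $u$ removed in case (ii), with destination $x$. In every round its new wire was open for one of its own lanes, so it could have been reached by a direct route. Apply Lemma \ref{lemPlan} to these routes, one token at a time. The triangle inequality gives
\[
d(x,u)\le e(u)+M\big(3S/M^2+S^{0.97}\big)\le0.99S+\sigma_1+4S/M<S.
\]
Thus $x$ is near.

Finally, by Lemma \ref{lemStints}(a), the regions of an owner removed in case (iii) contain at least $0.99S\kappa\sigma_1^\eps\ge0.99\kappa S^{1+\eps}M^{-7\eps}$ gates. Regions of different owners are disjoint, and $N\le\Gamma\kappa S^{1+\eps}$. So there are at most $1.02\,\Gamma M^{7\eps}$ such owners, which completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKS} M. Ajtai, J. Koml\'os, and E. Szemer\'edi. Sorting in $c\log n$ parallel steps. \emph{Combinatorica} 3 (1983), 1--19.
\bibitem{AU} S. Assaf and E. Upfal. Fault tolerant sorting networks. \emph{SIAM J. Discrete Math.} 4 (1991), 472--480. Preliminary version in FOCS 1990.
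\bibitem{Batcher} K. E. Batcher. Sorting networks and their applications. \emph{Proc. AFIPS Spring Joint Computer Conference} 32 (1968), 307--314.
\bibitem{BBHM} I. Benjamini, N. Berger, C. Hoffman, and E. Mossel. Mixing times of the biased card shuffling and the asymmetric exclusion process. \emph{Trans. Amer. Math. Soc.} 357 (2005), 3013--3029.
\bibitem{KLM} D. Kleitman, T. Leighton, and Y. Ma. On the design of reliable Boolean circuits that contain partially unreliable gates. \emph{J. Comput. System Sci.} 55 (1997), 385--401.
\bibitem{LM} T. Leighton and Y. Ma. Tight bounds on the size of fault-tolerant merging and sorting networks with destructive faults. \emph{SIAM J. Comput.} 29 (1999), 258--273.
\bibitem{LMP} T. Leighton, Y. Ma, and C. G. Plaxton. Breaking the $\Theta(n\log^2n)$ barrier for sorting with faults. \emph{J. Comput. System Sci.} 54 (1997), 265--304.
\bibitem{Lindstrom} B. Lindstr\"om. On the vector representations of induced matroids. \emph{Bull. London Math. Soc.} 5 (1973), 85--90.
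\bibitem{Ma} Y. Ma. An $O(n\log n)$-size fault-tolerant sorting network. \emph{Proc. 28th ACM Symposium on Theory of Computing} (1996).
\bibitem{Pippenger} N. Pippenger. On networks of noisy gates. \emph{Proc. 26th IEEE Symposium on Foundations of Computer Science} (1985).
\bibitem{Shen} E. Shen. Tighter bounds on the expected absorbing time of Ungarian Markov chains. arXiv preprint (2024).
\bibitem{Ungar} P. Ungar. $2N$ noncollinear points determine at least $2N$ directions. \emph{J. Combin. Theory Ser. A} 33 (1982), 343--347.
\bibitem{YY} A. C. Yao and F. F. Yao. On fault-tolerant networks for sorting. \emph{SIAM J. Comput.} 14 (1985), 120--128.
\end{thebibliography}

\end{document}
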